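\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb,latexsym}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\qed}{\hfill \ensuremath{\Box}}
\newcommand{\Ent}{\mathbb{H}}
\newenvironment{proof}
      {\medskip\noindent{\bf Proof:}\hspace{1mm}}
      {\hfill$\Box$\medskip}

\title{Removing long cycles does not require a tower}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The graph removal lemma says that a graph which is $\epsilon$-far from
being $H$-free contains a positive density $\delta$ of copies of $H$,
where $\delta$ depends only on $\epsilon$ and $H$. For every nonbipartite
$H$, the best known upper bound on $\delta^{-1}$, and on the number of
queries needed to test $H$-freeness, has been a tower of twos of height
logarithmic in $\epsilon^{-1}$. We show that a triple exponential in
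$O(\epsilon^{-3})$ suffices when $H$ is an odd cycle of length at least
seven. The same bound holds in Green's arithmetic removal lemma with at
least six variables, in every finite group. The proof uses no regularity
partition. It combines an entropy inequality for cycles with a protocol
from communication complexity. Two odd cycles remain, and we show that the
removal lemma for the five-cycle reduces to that for the triangle with
only a polynomial loss.
\end{abstract}

\section{Introduction}

In graph property testing, which goes back to Goldreich, Goldwasser, and
Ron \cite{GGR}, one tries to learn whether a large graph has a given
property by inspecting a few pairs of its vertices. A graph on $n$
vertices is {\it $\epsilon$-far} from a property if no graph with the
property differs from it in fewer than $\epsilon n^2$ pairs. A {\it
one-sided $\epsilon$-tester} is a randomized algorithm which always accepts
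graphs with the property and rejects graphs that are $\epsilon$-far from it
with probability at least $2/3$. Its {\it query complexity} is the number
of pairs it inspects. The property is {\it easily testable} if this number
can be taken polynomial in $\epsilon^{-1}$, and {\it hard} otherwise.

The basic example is {\it $H$-freeness}, the property of having no
subgraph isomorphic to a fixed graph $H$ on $h$ vertices. Let
$\delta(\epsilon,H)$ be the largest $\delta \leq 1$ such that, for all $n$,
every $n$-vertex graph which is $\epsilon$-far from being $H$-free has at
least $\delta n^h$ copies of $H$. The {\it graph removal lemma} asserts
that $\delta(\epsilon,H)>0$. It was proved for triangles by Ruzsa and
Szemer\'edi \cite{RuSz}; see \cite{CF} for its history and its many
applications. By a theorem of Goldreich and Trevisan \cite{GT}, the
one-sided query complexity of $H$-freeness is polynomially related to
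$1/\delta(\epsilon,H)$.

Alon \cite{Al} proved that $H$-freeness is easily testable exactly when
$H$ is bipartite. For every other $H$, a variant of Behrend's construction
\cite{Be} gives $\delta(\epsilon,H) \leq
\epsilon^{\Omega(\log(1/\epsilon))}$. The line between easy and hard has
since been drawn for many other properties. Alon and Fox \cite{AF} showed
that being a cograph is easily testable, while being perfect and being a
comparability graph are hard. The last open case of a single forbidden
induced subgraph, that of the four-cycle, was recently shown to be easy
\cite{C4a,C4b}. Alon and Fox also proposed comparing hard properties with
one another, and singled out the properties of being free of a fixed odd
cycle as a standard of comparison.

Very little is known about how hard these standard properties are. The
usual proof of the removal lemma, through Szemer\'edi's regularity lemma,
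bounds $1/\delta(\epsilon,H)$ by a tower of twos of height polynomial in
$\epsilon^{-1}$. Fox \cite{Fo} lowered the height to
$O(\log(1/\epsilon))$, and Moshkovitz and Shapira \cite{MS} gave another
proof of this bound. Whether a bound that is not of tower type exists is a
major open problem (see the survey of Gishboliner and Shapira \cite{GS}),
and to our knowledge it has not been decided for any nonbipartite graph.
Gishboliner, Shapira, and Wigderson \cite{GSW} showed that a graph which is
far from being free of one odd cycle has a polynomial density of every
{\it longer} odd cycle, but this gives no information on the original
cycle. Our main result removes the tower for all odd cycles but two.

\begin{theorem}\label{main}
For every odd $k \geq 7$ and $0<\epsilon \leq 1$,
$$1/\delta(\epsilon,C_k) \leq 2^{k^{2^{1400/\epsilon^3}}}.$$
In particular, $C_k$-freeness has a one-sided $\epsilon$-tester whose query
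complexity is a triple exponential in $O_k(\epsilon^{-3})$.
\end{theorem}

For example, an $n$-vertex graph in which every edge lies in exactly one
$C_7$ has $O(n^2/(\log\log\log n)^{1/3})$ edges, where the bound from
\cite{Fo} is $n^2/2^{\Omega(\log^* n)}$. The proof of Theorem \ref{main}
applies without change to directed cycles of any length $k \geq 6$.

The removal lemma has an arithmetic counterpart, proved by Green \cite{Gr}
for abelian groups and by Kr\'al', Serra, and Vena \cite{KSV} for all finite
groups. In $\mathbb{F}_p^d$ with $p$ fixed it holds with polynomial bounds,
by work of Fox and Lov\'asz \cite{FL} and of Fox, Lov\'asz, and Sauermann
\cite{FLS} which rests on the polynomial method. For general groups, and
already for cyclic groups, the known bounds are of tower type for every
number $k \geq 3$ of variables. We obtain the following.

\begin{theorem}\label{groups}
Let $k \geq 6$, $0<\epsilon \leq 1$, and
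$\delta=2^{-k^{2^{1400/\epsilon^3}}}$. Let $A_1,\ldots,A_k$ be subsets of a
group of order $n$. If the equation $a_1a_2\cdots a_k=1$ has fewer than
$\delta n^{k-1}$ solutions with $a_i \in A_i$, then all of them can be
destroyed by deleting fewer than $\epsilon n$ elements from each $A_i$.
\end{theorem}

Our argument cuts a cycle into two paths of length at least three, and so
it gives no new bound for the triangle or the five-cycle. It does show, in
the spirit of the comparisons proposed in \cite{AF}, that up to polynomial
changes testing $C_5$-freeness is no harder than testing triangle-freeness.

\begin{theorem}\label{five}
There is an absolute constant $C$ such that $\delta(\epsilon,C_5) \geq
\left(\epsilon \cdot \delta(\epsilon^C,K_3)\right)^C$ for all
$0<\epsilon \leq 1/2$.
\end{theorem}

The idea behind Theorem \ref{main} is to look at codegrees. Suppose that
a graph has $\epsilon n^2$ edge-disjoint $k$-cycles but very few $k$-cycles
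in all. We show that for each $t$ in a long range, $\Omega(\epsilon^3n^2)$
pairs of vertices have between $2^{-t^3}n$ and $2^{-t}n$ common neighbors.
This cannot happen for more than $O(\epsilon^{-3})$ disjoint intervals.
To find these pairs, we take a random set of $2^{O(t)}$ vertices, which
contains a common neighbor of almost every pair of codegree at least
$2^{-t}n$. Classifying the vertices by their neighborhoods in this set
would create $2^{2^{O(t)}}$ classes, and repeating such a step is what
produces a tower. We instead classify the edge-disjoint cycles by a
protocol of Aho, Ullman, and Yannakakis \cite{AUY}, which needs only
$2^{O(t^2)}$ classes. An entropy argument then produces the required pairs.
Its key feature is that the {\it number} of pairs it produces does not
depend on the number of classes.

Section \ref{entsect} contains the entropy argument. Theorems \ref{main}
and \ref{groups} are proved in Section \ref{longsect}, and Theorem
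\ref{five} in Section \ref{shortsect}. The last section lists some open
problems. All logarithms are in base $2$, and the constants are chosen for
convenience.

\section{Maximum entropy spreads the diagonals}\label{entsect}

All our random variables take values in finite sets, and $\Ent$ denotes
Shannon entropy. Besides the chain rule and submodularity, we use the
following standard fact. If $Y$ takes values in $\Omega$ and $S$ is a
nonempty subset of $\Omega$, then
\begin{equation}\label{spread}
\mathbb{P}[Y \in S] \cdot \log \frac{|\Omega|}{|S|}
\leq \log|\Omega|-\Ent(Y)+1.
\end{equation}
Indeed, with $\pi=\mathbb{P}[Y \in S]$, revealing first whether $Y \in S$
gives $\Ent(Y) \leq 1+\pi\log|S|+(1-\pi)\log|\Omega|$.

Let $X=(X_0,\ldots,X_{m-1})$ be a random vector, with indices read modulo
$m$. A random vector $Y=(Y_0,\ldots,Y_{m-1})$ {\it agrees with $X$ on the
cycle} if $(Y_i,Y_{i+1})$ has the same distribution as $(X_i,X_{i+1})$ for
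every $i$. The distributions of these vectors form a nonempty compact set,
so one of them has maximum entropy. It is well known that such a maximizer
has a Markov property, which can be seen by taking conditionally
independent copies as in the work of Zhang and Yeung \cite{ZY}. The next
lemma records the consequence that we need.

\begin{lemma}\label{diag}
Let $m \geq 4$, and let $Y$ have maximum entropy among the random vectors
which agree with $X$ on the cycle. Then
$$\Ent(Y_0,Y_2)+\Ent(Y_1,Y_3) \geq \Ent(X_0,X_1)+\Ent(X_2,X_3).$$
\end{lemma}
\begin{proof}
Fix $i$, and replace $Y_i$ by a fresh sample from its conditional
distribution given $(Y_{i-1},Y_{i+1})$. This changes neither the
distribution of $(Y_{i-1},Y_i,Y_{i+1})$ nor that of $(Y_j)_{j \neq i}$, so
the new vector still agrees with $X$ on the cycle. The entropy increases by
$$\Ent(Y_i \mid Y_{i-1},Y_{i+1})-\Ent(Y_i \mid (Y_j)_{j \neq i}) \geq 0.$$
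By maximality this difference is zero. Hence, given its two neighbors on
the cycle, $Y_i$ is independent of the other coordinates.

Write $h_{02}$ for $\Ent(Y_0,Y_2)$, and similarly for other sets of
indices. The cases $i=1$ and $i=2$ give
$$h_{0123}=h_{012}+h_{023}-h_{02} \qquad \mbox{and} \qquad
h_{0123}=h_{013}+h_{123}-h_{13},$$
while submodularity gives
$$h_{0123} \leq h_{012}+h_{013}-h_{01} \qquad \mbox{and} \qquad
h_{0123} \leq h_{023}+h_{123}-h_{23}.$$
The same four triples occur in the two lines. Comparing their sums, we get
$h_{02}+h_{13} \geq h_{01}+h_{23}$, which is the desired inequality.
\end{proof}

Now let $W_0,\ldots,W_\ell$ be disjoint sets of $n$ vertices each. Let
$\mathcal{P}$ be a family of edge-disjoint paths $w_0w_1\ldots w_\ell$ with
$w_i \in W_i$, partitioned into classes, and let $F$ be the union of these
paths. Call a pair $(y_0,y_2) \in W_0 \times W_2$ {\it linked} if it
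extends to a path $y_0y_1\ldots y_\ell$ of $F$, with $y_i \in W_i$, such
that some class contains both a path starting at $y_0$ and a path ending at
$y_\ell$. The path $y_0y_1\ldots y_\ell$ itself need not belong to
$\mathcal{P}$, and its edges may come from different classes.

\begin{theorem}\label{linked}
Suppose that $\ell \geq 3$, that $|\mathcal{P}| \geq \alpha n^2$ with
$0<\alpha \leq 1$, and that there are at most $N$ classes. Then at least
$\alpha^3n^2/3$ linked pairs have at least $(\alpha/N)^{4\ell}n$ common
neighbors in $F$.
\end{theorem}
\begin{proof}
Let $X_0X_1\ldots X_\ell$ be a uniformly random member of $\mathcal{P}$,
let $K$ be its class, and put $\lambda=\log(1/\alpha)$. As the paths are
edge-disjoint,
\begin{equation}\label{edges}
\Ent(X_i,X_{i+1})=\log|\mathcal{P}| \geq 2\log n-\lambda
\qquad \mbox{for } 0 \leq i<\ell.
\end{equation}
We close the path into a cycle by means of $K$. That is, we let
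$X=(X_0,\ldots,X_\ell,K)$, and we let $Y=(Y_0,\ldots,Y_\ell,L)$ have maximum
entropy among the vectors which agree with $X$ on the cycle. With
probability one, $Y_0Y_1\ldots Y_\ell$ is a path of $F$, and the class $L$
contains a path starting at $Y_0$ and a path ending at $Y_\ell$. So every
value taken by $(Y_0,Y_2)$ with positive probability is a linked pair.
Since $\ell \geq 3$ and $\Ent(Y_1,Y_3) \leq 2\log n$, Lemma \ref{diag} and
(\ref{edges}) give
\begin{equation}\label{diagent}
\Ent(Y_0,Y_2) \geq 2\log n-2\lambda.
\end{equation}

We next bound $\Ent(Y)$ from below by exhibiting a competitor
$Z=(Z_0,\ldots,Z_\ell,K')$. Sample $(Z_0,Z_1,K')$ from the distribution of
$(X_0,X_1,K)$. Then, for $i=1,\ldots,\ell-1$ in turn, sample $Z_{i+1}$ from
the distribution of $X_{i+1}$ given that $X_i=Z_i$ and $K=K'$. By
induction, $(Z_i,Z_{i+1},K')$ is distributed as $(X_i,X_{i+1},K)$ for
$0 \leq i<\ell$. Thus $Z$ agrees with $X$ on the cycle. By (\ref{edges}),
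$$\Ent(X_{i+1} \mid X_i,K) \geq \Ent(X_i,X_{i+1})-\Ent(X_i,K)
\geq \log n-\lambda-\log N,$$
and therefore
$$\Ent(Y) \geq \Ent(Z)=\Ent(X_0,X_1,K)+\sum_{i=1}^{\ell-1}
\Ent(X_{i+1} \mid X_i,K) \geq (\ell+1)\log n-\ell\lambda-(\ell-1)\log N.$$
The coordinates of $Y$ other than $Y_1$ have joint entropy at most
$\ell\log n+\log N$. Subtracting, and using that conditioning on fewer
variables cannot decrease entropy, we obtain
$$\Ent(Y_1 \mid Y_0,Y_2) \geq \log n-\ell\log(N/\alpha).$$

Define the random variable $\rho \in (0,1]$ by letting $\rho n$ be the
number of common neighbors of $Y_0$ and $Y_2$ in $F$. As $Y_1$ is one of
them, $\Ent(Y_1 \mid Y_0,Y_2) \leq \mathbb{E}[\log(\rho n)]$, so that
$\mathbb{E}[\log(1/\rho)] \leq \ell\log(N/\alpha)$. By Markov's inequality,
$\rho \geq (\alpha/N)^{4\ell}$ with probability at least $3/4$. Hence the
set $S$ of linked pairs with at least $(\alpha/N)^{4\ell}n$ common
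neighbors contains $(Y_0,Y_2)$ with probability at least $3/4$. Now
(\ref{spread}) and (\ref{diagent}) give
$\frac{3}{4}\log(n^2/|S|) \leq 2\lambda+1$, and so
$|S| \geq 2^{-4/3}\alpha^{8/3}n^2 \geq \alpha^3n^2/3$.
\end{proof}

\section{Removing long cycles}\label{longsect}

It is convenient to work with a partite form of the removal lemma. For
$k \geq 3$, a {\it $k$-cyclic graph of order $n$} is a graph whose vertex
set is the disjoint union of sets $V_0,\ldots,V_{k-1}$ of size $n$, and in
which each edge joins $V_i$ to $V_{i+1}$ for some $i$ modulo $k$. A {\it
transversal cycle} is a cycle $v_0v_1\ldots v_{k-1}$ with $v_i \in V_i$. For
$0<\epsilon \leq 1$, let $\delta_k(\epsilon)$ be the largest $\delta$ such
that, for all $n$, every $k$-cyclic graph of order $n$ with at least
$\epsilon n^2$ edge-disjoint transversal cycles has at least $\delta n^k$
transversal cycles. The goal of this section is the following bound.

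\begin{theorem}\label{partite}
For $k \geq 6$ and $0<\epsilon \leq 1$, we have
$\delta_k(\epsilon) \geq 2^{-k^{2^{1300/\epsilon^3}}}$.
\end{theorem}

We need two lemmas, neither of which is new. The first is a form of the
halving argument of Aho, Ullman, and Yannakakis \cite{AUY}, also familiar
from Yannakakis' protocol for the clique versus independent set problem
\cite{Ya}. A {\it rectangle} in $X \times Y$ is a set $X' \times Y'$ with
$X' \subseteq X$ and $Y' \subseteq Y$.

\begin{lemma}\label{protocol}
Let $B,D$ be finite sets with $|D|<2^r$, where $r \geq 0$ is an integer, and
let $M \subseteq B \times D$. Let $X,Y$ be disjoint sets, and suppose that
each $z \in X \cup Y$ is given sets $B_z \subseteq B$ and $D_z \subseteq D$
such that
$$B_x \times D_x \subseteq M \ \mbox{ for } x \in X, \qquad
(B_y \times D_y) \cap M=\emptyset \ \mbox{ for } y \in Y.$$
Then $X \times Y$ can be covered by at most $(|B|+1)^r$ rectangles, each
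of which is of {\em type $B$}, meaning that $B_x \cap B_y=\emptyset$ for
all its pairs $(x,y)$, or of {\em type $D$}, meaning that
$D_x \cap D_y=\emptyset$ for all its pairs $(x,y)$.
\end{lemma}
\begin{proof}
We use induction on $r$. If $r=0$, then $D$ is empty and $X \times Y$ is of
type $D$. Let $r \geq 1$. For $b \in B$ put $M(b)=\{d:(b,d) \in M\}$, and
call $b$ {\it light} if $|M(b)| \leq |D|/2$ and {\it heavy} otherwise.

For light $b$, let $X_b=\{x \in X: b \in B_x\}$. Every $x \in X_b$ has
$D_x \subseteq M(b)$, so on $X_b \times Y$ the sets $D_x \cap D_y$ do not
change when we restrict $D$, $M$, and all the sets $D_z$ to $M(b)$. As
$|M(b)|<2^{r-1}$, we can cover $X_b \times Y$ by at most $(|B|+1)^{r-1}$
rectangles of the two types. For heavy $b$, let
$Y_b=\{y \in Y: b \in B_y\}$. Every $y \in Y_b$ has
$D_y \subseteq D \setminus M(b)$, and this set has size less than
$2^{r-1}$. We can therefore cover $X \times Y_b$ in the same way.

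The remaining pairs $(x,y)$ are those for which all elements of $B_x$ are
heavy and all elements of $B_y$ are light. They form one rectangle of type
$B$. Altogether we have used at most $|B|(|B|+1)^{r-1}+1 \leq (|B|+1)^r$
rectangles.
\end{proof}

The second lemma is the removal lemma for paths.

\begin{lemma}\label{paths}
Let $\gamma>0$, and let $U_1,\ldots,U_m$ be disjoint sets of at most $n$
vertices each in a graph. If there are fewer than $(\gamma n)^m$ paths
$u_1\ldots u_m$ with $u_i \in U_i$, then we can mark at most $\gamma n$
vertices and at most $(m-1)\gamma n^2$ edges so that each such path contains
a marked vertex or a marked edge.
\end{lemma}
\begin{proof}
Let $R_1=U_1$, and let $R_{i+1}$ be the set of vertices of $U_{i+1}$ with
at least $\gamma n$ neighbors in $R_i$. At least $(\gamma n)^{m-1}$ of the
paths end at each vertex of $R_m$, so $|R_m|<\gamma n$. Mark the vertices of
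$R_m$ and, for each $i<m$, the at most $\gamma n^2$ edges between $R_i$ and
$U_{i+1} \setminus R_{i+1}$. A path starts in $R_1$, so if it has no marked
edge then it ends in $R_m$.
\end{proof}

Let $G$ be a $k$-cyclic graph of order $n$ with $k \geq 6$. A {\it
diagonal} of $G$ is one of the $2n^2$ pairs in $V_0 \times V_2$ or in
$V_0 \times V_{k-2}$. Its {\it codegree} is the number of common neighbors
of its two vertices. These lie in $V_1$ in the first case and in $V_{k-1}$
in the second. The next theorem is the heart of the proof.

\begin{theorem}\label{window}
Let $k \geq 6$ and $0<\epsilon \leq 1$, and let
$t \geq 24k+3\log(1/\epsilon)$ be an integer. Let $G$ be a $k$-cyclic graph
of order $n$ which has at least $\epsilon n^2$ edge-disjoint transversal
cycles, but at most $2^{-5kt}n^k$ transversal cycles in all. Then at least
$\epsilon^3n^2/400$ diagonals of $G$ have codegree in the interval
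$[2^{-t^3}n,2^{-t}n)$.
\end{theorem}
\begin{proof}
Let $s=2^{2t}$ and $\gamma=2^{-5t}$. Form $B \subseteq V_1$ and
$D \subseteq V_{k-1}$ by drawing $s$ vertices from each of these two parts,
uniformly and independently. Call a diagonal {\it missed} if it has
codegree at least $2^{-t}n$ but has no common neighbor in $B \cup D$. Each
diagonal is missed with probability at most
$(1-2^{-t})^s \leq e^{-2^t} \leq 2^{-t}$. So, with probability at least
$1/2$, there are at most $4 \cdot 2^{-t}n^2 \leq \epsilon^3n^2/400$ missed
diagonals. Also, a random pair in $V_1 \times V_{k-1}$ lies on average in
at most $2^{-5kt}n^{k-2}=2^{-10t}(\gamma n)^{k-2}$ transversal cycles. By
Markov's inequality and the union bound, the probability that some pair in
$B \times D$ lies in at least $(\gamma n)^{k-2}$ of them is at most
$s^22^{-10t}<1/2$. We may therefore fix $B$ and $D$, each of size at most
$s$, such that
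\begin{itemize}
\item at most $\epsilon^3n^2/400$ diagonals are missed, and
\item every $(b,d) \in B \times D$ lies in fewer than $(\gamma n)^{k-2}$
transversal cycles.
\end{itemize}

Let $\mathcal{C}$ be a family of at least $\epsilon n^2$ edge-disjoint
transversal cycles. Note that each vertex lies in at most $n$ members of
$\mathcal{C}$. We discard a few members for each pair
$(b,d) \in B \times D$. Let $M$ be the set of these pairs which have at
least $\gamma n$ common neighbors in $V_0$. If $(b,d) \notin M$, we discard
the at most $\gamma n^2$ members which pass through a common neighbor of
$b$ and $d$ in $V_0$. Now let $(b,d) \in M$. Call a path
$u_2u_3\ldots u_{k-2}$ of $G$ a {\it $(b,d)$-path} if $u_i \in V_i$ for all
$i$, $u_2$ is adjacent to $b$, and $u_{k-2}$ is adjacent to $d$. Each
$(b,d)$-path extends to at least $\gamma n$ transversal cycles through $b$
and $d$, so there are fewer than $(\gamma n)^{k-3}$ such paths. We apply
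Lemma \ref{paths} to them with $m=k-3$, and discard the at most
$(k-3)\gamma n^2$ members of $\mathcal{C}$ which contain a marked vertex or
edge.

In total we discard at most $s^2k\gamma n^2=k2^{-t}n^2 \leq \epsilon n^2/2$
members. Let $\mathcal{C}'$ be the family that remains, and let $G'$ be the
graph formed by the vertices and edges of its members. Let $X$ and $Y$ be
the sets of vertices of $G'$ in $V_0$ and in $V_3$, respectively. For
$x \in X$, let $B_x$ and $D_x$ be the sets of vertices of $B$ and of $D$
which are adjacent to $x$ in $G$. For $y \in Y$, define $B_y$ and $D_y$ as
follows.
\begin{itemize}
\item A vertex $b \in B$ is in $B_y$ if it is adjacent in $G$ to some
$u_2 \in V_2$ such that $u_2y$ is an edge of $G'$.
\item A vertex $d \in D$ is in $D_y$ if it is adjacent in $G$ to the last
vertex of some path $yu_4\ldots u_{k-2}$ of $G'$ with $u_i \in V_i$.
\end{itemize}
If $(b,d) \notin M$, then no vertex of $X$ is adjacent to both $b$ and $d$.
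Hence $B_x \times D_x \subseteq M$ for all $x \in X$. If
$(b,d) \in B_y \times D_y$, then $G'$ contains a $(b,d)$-path through $y$.
This is impossible for $(b,d) \in M$, since $G'$ has no marked vertex or
edge. Hence $B_y \times D_y$ is disjoint from $M$ for all $y \in Y$.

By Lemma \ref{protocol} with $r=2t+1$, the set $X \times Y$ is covered by
at most
$$(2^{2t}+1)^{2t+1} \leq 2^{(2t+1)^2} \leq 2^{5t^2}=:N$$
rectangles of type $B$ or $D$. Assign each cycle $v_0v_1\ldots v_{k-1}$ in
$\mathcal{C}'$ to one of these rectangles which contains $(v_0,v_3)$. As
$|\mathcal{C}'| \geq \epsilon n^2/2$, one of the following cases holds.
\vspace{0.3cm}

\noindent
Case 1: At least $\epsilon n^2/4$ cycles are assigned to rectangles of type
$B$.

Let $\mathcal{P}$ consist of the paths $v_0v_1v_2v_3$ of these cycles,
divided into classes according to the assigned rectangle. Here $\ell=3$.
Let $(y_0,y_2) \in V_0 \times V_2$ be a linked pair, witnessed by a path
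$y_0y_1y_2y_3$, which is a path of $G'$. Some rectangle of type $B$ contains
a pair with first coordinate $y_0$ and a pair with second coordinate $y_3$,
and so it contains $(y_0,y_3)$. A common neighbor of $y_0$ and $y_2$ in $B$
would belong to $B_{y_0} \cap B_{y_3}$, which is empty. So there is no such
common neighbor in $G$.
\vspace{0.3cm}

\noindent
Case 2: At least $\epsilon n^2/4$ cycles are assigned to rectangles of type
$D$.

Let $\mathcal{P}$ consist of the paths $v_0v_{k-1}v_{k-2}\ldots v_3$ of
these cycles, again divided according to the assigned rectangle. Here
$\ell=k-3$, which is at least $3$ because $k \geq 6$. Let
$(y_0,y_2) \in V_0 \times V_{k-2}$ be a linked pair, witnessed by a path
$y_0y_1\ldots y_\ell$ of $G'$. As before, $(y_0,y_\ell)$ lies in a rectangle
of type $D$. The path $y_\ell y_{\ell-1}\ldots y_2$ shows that every
neighbor of $y_2$ in $D$ belongs to $D_{y_\ell}$. Since
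$D_{y_0} \cap D_{y_\ell}$ is empty, no vertex of $D$ is adjacent in $G$ to
both $y_0$ and $y_2$.
\vspace{0.3cm}

In either case, every linked pair is a diagonal with no common neighbor in
$B \cup D$. Apply Theorem \ref{linked} with $\alpha=\epsilon/4$. As
$\alpha \geq 2^{-t}$ and $t \geq 24k$, we obtain at least
$\epsilon^3n^2/192$ linked pairs of codegree at least
$$(\alpha/N)^{4\ell}n \geq 2^{-4k(5t^2+t)}n \geq 2^{-24kt^2}n
\geq 2^{-t^3}n.$$
Those of codegree at least $2^{-t}n$ are missed, so there are at most
$\epsilon^3n^2/400$ of them. Since
$\frac{1}{192}-\frac{1}{400}>\frac{1}{400}$, the theorem follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{partite}:}
Let $J=\lfloor 800/\epsilon^3 \rfloor$,
$t_0=\lceil 24k+3\log(1/\epsilon) \rceil$, and $t_{j+1}=t_j^3$. Suppose that
a $k$-cyclic graph of order $n$ has at least $\epsilon n^2$ edge-disjoint
transversal cycles and at most $2^{-5kt_J}n^k$ transversal cycles. Then
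Theorem \ref{window} applies with each of $t_0,\ldots,t_J$. The intervals
$[2^{-t_{j+1}}n,2^{-t_j}n)$ are disjoint, so there are at least
$(J+1)\epsilon^3n^2/400>2n^2$ diagonals, which is absurd. Hence
$\delta_k(\epsilon) \geq 2^{-5kt_J}$. Finally,
$5k \leq t_0 \leq 25k/\epsilon \leq k^{4/\epsilon}$ and
$3^{800}<2^{1268}$, so
$$5kt_J \leq t_J^2 \leq k^{(8/\epsilon)3^J} \leq k^{2^{1300/\epsilon^3}}.$$
This is the claimed bound. \qed
\medskip

\noindent{\bf Proof of Theorem \ref{main}:}
We show that for every $k \geq 3$,
\begin{equation}\label{transfer}
\delta(\epsilon,C_k) \geq \left(\delta_k(\epsilon)/k^2\right)^k.
\end{equation}
Write $\delta=\delta_k(\epsilon)$, which we may assume is positive. Let $G$
be an $n$-vertex graph which is $\epsilon$-far from being $C_k$-free. A
maximal family of edge-disjoint copies of $C_k$ in $G$ has at least
$\epsilon n^2/k$ members. Form a $k$-cyclic graph in which each $V_i$ is a
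copy of $V(G)$, and $u \in V_i$ is joined to $v \in V_{i+1}$ if $uv$ is an
edge of $G$. The $k$ rotations of each member of our family give at least
$\epsilon n^2$ edge-disjoint transversal cycles altogether. So $G$ has at
least $\delta n^k$ closed walks of length $k$, of which at most
$k^2n^{k-1}/2$ repeat a vertex. If $n \geq k^2/\delta$, it follows that $G$
has at least $\delta n^k/(4k) \geq (\delta/k^2)^kn^k$ copies of $C_k$.
Otherwise $(\delta/k^2)^kn^k<1$, and a single copy is enough. This proves
(\ref{transfer}).

With $A=2^{1300/\epsilon^3}$, Theorem \ref{partite} and (\ref{transfer})
give
$$\log(1/\delta(\epsilon,C_k)) \leq k(k^A+2\log k) \leq k^{A+2}
\leq k^{2^{1400/\epsilon^3}}.$$
The tester draws $\lceil 2/\delta(\epsilon,C_k) \rceil$ random $k$-tuples of
vertices and rejects if one of them, in the order drawn, forms a $k$-cycle.
It never rejects a $C_k$-free graph, and it accepts an $\epsilon$-far graph
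with probability at most $e^{-2}<1/3$. \qed
\medskip

\noindent{\bf Proof of Theorem \ref{groups}:}
We use the construction of Kr\'al', Serra, and Vena \cite{KSV}. Take a
maximal family of solutions, any two of which differ in every coordinate.
Deleting from each $A_i$ the $i$th coordinates of its members destroys all
solutions, so it suffices to show that the family has fewer than
$\epsilon n$ members. Suppose not. Let $V_0,\ldots,V_{k-1}$ be copies of the
group, put $V_k=V_0$, and join $g \in V_{i-1}$ to $ga \in V_i$ for all
$a \in A_i$ and $1 \leq i \leq k$. Each solution gives $n$ edge-disjoint
transversal cycles, one through each vertex of $V_0$, and every transversal
cycle arises in this way. Distinct members of our family give cycles with
no common edge. By Theorem \ref{partite}, there are at least $\delta n^k$
transversal cycles and hence at least $\delta n^{k-1}$ solutions, a
contradiction. \qed

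\section{Five-cycles are no harder than triangles}\label{shortsect}

Lemma \ref{diag} also allows us to split a cycle along a diagonal into two
shorter cycles. Fox, Lov\'asz, and Sauermann \cite{FLS} used an induction of
this kind, with a different proof, for the arithmetic removal lemma in
vector spaces.

\begin{theorem}\label{split}
Let $k \geq 4$, $0<\epsilon \leq 1$, $\beta=(\epsilon/2)^{16}$, and
$\gamma=\beta/k$. Then
$\delta_k(\epsilon) \geq \beta\,\delta_3(\gamma)\,\delta_{k-1}(\gamma)$.
\end{theorem}
\begin{proof}
Suppose that a $k$-cyclic graph of order $n$ has a family of at least
$\epsilon n^2$ edge-disjoint transversal cycles, but has fewer than
$\beta\delta_3(\gamma)\delta_{k-1}(\gamma)n^k$ transversal cycles. Let $X$ be
a uniformly random member of the family, and let $Y$ have maximum entropy
among the vectors which agree with $X$ on the cycle. Then $Y$ is a random
transversal cycle which uses any given edge with probability at most
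$1/(\epsilon n^2)$. Lemma \ref{diag} gives
$\Ent(Y_0,Y_2) \geq 2\log n-2\log(1/\epsilon)$. So, by (\ref{spread}), every
$S \subseteq V_0 \times V_2$ with $|S| \leq \beta n^2$ satisfies
\begin{equation}\label{small}
\mathbb{P}[(Y_0,Y_2) \in S] \leq \frac{2\log(1/\epsilon)+1}{\log(1/\beta)}
\leq \frac{1}{8}.
\end{equation}

Let $S_1$ be the set of pairs $(v_0,v_2) \in V_0 \times V_2$ with fewer than
$\delta_3(\gamma)n$ common neighbors in $V_1$. Let $S_2$ be the set of those
joined by fewer than $\delta_{k-1}(\gamma)n^{k-3}$ paths
$v_2v_3\ldots v_{k-1}v_0$ with $v_i \in V_i$. A pair in neither set lies in
at least $\delta_3(\gamma)\delta_{k-1}(\gamma)n^{k-2}$ transversal cycles.
Thus there are fewer than $\beta n^2$ such pairs, and by (\ref{small}) we
have $(Y_0,Y_2) \in S_1 \cup S_2$ with probability at least $7/8$.

Consider the $3$-cyclic graph on $V_0,V_1,V_2$ formed by the original edges
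meeting $V_1$ and the pairs in $S_1$. It has fewer than $\delta_3(\gamma)n^3$
triangles, so a maximal family of edge-disjoint triangles in it has fewer
than $\gamma n^2$ members. If $(Y_0,Y_2) \in S_1$, then $Y_0Y_1Y_2$ is a
triangle of this graph and shares an edge with one of these members. Using
(\ref{small}) for the edge $Y_0Y_2$, we get
$$\mathbb{P}[(Y_0,Y_2) \in S_1] \leq \frac{1}{8}+\frac{2\gamma}{\epsilon}.$$
The same reasoning applies to the $(k-1)$-cyclic graph on
$V_0,V_2,V_3,\ldots,V_{k-1}$ formed by the original edges not meeting $V_1$
and the pairs in $S_2$. It gives
$$\mathbb{P}[(Y_0,Y_2) \in S_2] \leq
\frac{1}{8}+\frac{(k-2)\gamma}{\epsilon}.$$
The two bounds add up to $1/4+\beta/\epsilon<7/8$, a contradiction.
\end{proof}

Let $\epsilon \leq 1/2$. Apply Theorem \ref{split} with $k=5$ and then with
$k=4$. As $\delta_3$ is nondecreasing, we find that
$\delta_5(\epsilon) \geq \eta^2\delta_3(\eta)^3$ for some
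$\eta \geq \epsilon^{C_0}$, where $C_0$ is an absolute constant. A $3$-cyclic
graph of order $n$ with $\eta n^2$ edge-disjoint triangles has $3n$ vertices
and is $\eta/9$-far from being triangle-free, so
$\delta_3(\eta) \geq \delta(\eta/9,K_3)$. Together with (\ref{transfer}),
this proves Theorem \ref{five}. \qed

\section{Concluding Remarks}

The main problem left open is whether the tower can be avoided for the
triangle. By Theorems \ref{main} and \ref{five}, a bound of fixed height for
the triangle would give one for every odd cycle. The five-cycle looks like
a natural next step. For $k=5$ the paths in Case 2 of the proof of Theorem
\ref{window} have length two, and then the fourth variable in Lemma
\ref{diag} is the class of the path rather than a vertex, so that
(\ref{diagent}) is lost. Does Theorem \ref{linked} have an analogue for
$\ell=2$ when no two paths of $\mathcal{P}$ have the same pair of ends?

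If $H$ contains $C_k$ and has a homomorphism to $C_k$, then the removal
lemmas for $H$ and for $C_k$ are polynomially related (see \cite{Al,GS}).
So, for odd $k \geq 7$, all these graphs $H$ also have removal lemmas with
a bound that is triple exponential in a power of $\epsilon^{-1}$. It would
be interesting to determine exactly which graphs admit a bound of fixed
height.

Finally, a large gap remains between Theorem \ref{main} and the lower bound
$\epsilon^{-\Omega(\log(1/\epsilon))}$ on $1/\delta(\epsilon,C_k)$. Our proof
uses $O(\epsilon^{-3})$ intervals of codegrees, and raises $t$ to a fixed
power in passing from one interval to the next. Reducing the number of
intervals to $O(\log(1/\epsilon))$ would save one exponential, and so would
replacing the power of $t$ by a multiple of $t$. We do not know whether, for
some fixed odd $k$, the property of being $C_k$-free can be tested with a
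number of queries that is quasipolynomial in $\epsilon^{-1}$.

\end{document}
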